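\documentclass[11pt]{article}
\usepackage[margin=1.05in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\diff}{\mathop{}\!\mathrm d}
\newcommand{\bsep}{\beta_{\mathrm{sep}}}
\newcommand{\eps}{\varepsilon}
\setlist[enumerate]{label=(\roman*),itemsep=2pt,topsep=3pt}

\title{Minimax rates for Gaussian mixtures invariant under a compact group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We estimate a vector $\theta\in\R^d$ from $n$ copies that are moved by random elements of a compact group $G$ of isometries and corrupted by Gaussian noise of level $\sigma$. For finite $G$ and fixed $\theta$, Brunel proved that maximum likelihood recovers one component of $\theta$ at the rate $n^{-1/2}$ and the other at the rate $n^{-1/4}$. We prove a bound that holds for every compact group and every sample size, uniformly in $\theta$ and $\sigma$. It shows that the minimax risk over $\R^d$ is of order $\sigma n^{-1/(2\kappa)}$ and that maximum likelihood attains it. The exponent $\kappa$ is rational. It lies between the degree needed to separate the orbits by invariant polynomials and the degree needed to generate these polynomials, and it equals the former when $G$ is abelian. Near a given signal, the minimax exponent is that of its stabilizer.
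\end{abstract}

\section{Introduction}

Many imaging experiments produce a large number of noisy copies of one object, each in an unknown position. The usual idealization, called multi-reference alignment or orbit recovery, is
\[
Y_i=g_i\theta^*+\sigma\eps_i,\qquad i=1,\dots,n.
\]
Here $\theta^*\in\R^d$ is unknown, the $g_i$ follow the Haar distribution on a known compact group $G\subseteq \mathcal O(d)$, the $\eps_i$ are standard Gaussian vectors, and all these variables are independent. The observations follow a Gaussian mixture, finite or continuous, whose centers form the orbit of $\theta^*$. Only this orbit is identifiable, so errors are measured by $\rho(\theta,\theta')=\min_{g\in G}\|g\theta-\theta'\|$. Dividing by $\sigma$, we take $\sigma=1$ unless stated otherwise. A bound that is uniform over $\theta^*\in\R^d$ then covers every signal-to-noise ratio.

Our starting point is the work of Brunel \cite{Bru} on finite groups. Let $\bar H$ be the projection onto the vectors fixed by the stabilizer $H$ of $\theta^*$. He proved that the Fisher information has the same null space as $\bar H$. He also proved that the maximum likelihood estimator (MLE) has error $O_\PP(n^{-1/2})$ in the range of $\bar H$ and $O_\PP(n^{-1/4})$ in its null space. These statements are asymptotic and concern one fixed $\theta^*$. He noted that the hidden constants should blow up when two centers approach each other, and he expected an extension to compact groups.

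Most other results concern high noise, and assume either a fixed accuracy or a nondegenerate signal. At fixed accuracy, the sample complexity is governed by the degree of the invariant polynomials that determine the orbit \cite{APS,BBK}. The Fisher information at generic signals is described in \cite{FSWW,FLSWX}. Balanov, Bendory and Edidin \cite{BBE} let the accuracy shrink, assuming that the moments can be stably inverted near the signal, and Mallik \cite{Mal} states rates for finite groups in terms of a local order of vanishing of the invariants. The closest work is that of Bandeira, Niles-Weed and Rigollet \cite{BNR}. They compare the Kullback--Leibler divergence with differences of moment tensors when the noise dominates the signal. Under a quadratic lower bound on this divergence, they bound the risk of the MLE up to a remainder $C_\sigma\log n/n$, which they suspect to be an artifact. They also find the minimax rate for band-limited signals on the circle whose nonzero Fourier coefficients are bounded below, and they ask for the rate without that assumption.

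For general mixtures with $m$ components, the minimax rate is $n^{-1/(4m-2)}$ \cite{HK,WY,DWYZ}, and local rates for equally weighted atoms are studied in \cite{HMLM}. These results do not use the group. For permutations of the coordinates, for instance, $m=d!$, while the correct rate turns out to be $n^{-1/(2d)}$.

We assume nothing about the signal, the noise level or the compact group. We show that the Kullback--Leibler divergence is equivalent, on all of $\R^d\times\R^d$, to the square of a metric $D$ defined by smooth invariant functions (Theorem~\ref{thm:geometry}). In this metric the MLE has error $O(n^{-1/2})$, with a constant that depends only on $G$ (Theorem~\ref{thm:mle}). We deduce that it attains the minimax rate $\sigma n^{-1/(2\kappa)}$, for an exponent $\kappa$ defined from the invariants of $G$ (Theorem~\ref{thm:minimax}). Theorem~\ref{thm:local} extends Brunel's two rates to compact groups, gives the local minimax rate near every signal, and makes the dependence on $\theta^*$ explicit for finite groups. The remainder in \cite{BNR} disappears, and the answer to their question is $\min(1,\sigma n^{-1/(4s-2)})$ for band limit $s\ge2$.

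The main tool is a Lipschitz form of Schwarz's theorem \cite{Sch}, which says that smooth invariant functions are smooth functions of invariant polynomials. Versions with finitely many derivatives are due to Barban\c con \cite{Bar} for reflection groups and to Rumberger \cite{Rum} for compact groups. We need to know how many derivatives suffice, and we need uniformity at infinity. We obtain both by rescaling and induction over slices, a method that Parusi\'nski and Rainer \cite{PR} use to lift curves from orbit spaces.

Section~\ref{sec:geometry} treats the population likelihood, Section~\ref{sec:rates} derives the rates, and Section~\ref{sec:examples} computes $\kappa$ in examples. The lemmas are proved in the appendix.

\paragraph{Notation}
The Haar probability measure is $\diff g$. The $j$-th differential of $f$ is $\diff^jf$, and $\|\cdot\|$ is the Euclidean norm of a vector or a tensor. Smooth means $C^\infty$. We write $A\asymp B$ for $cB\le A\le CB$. Unless stated otherwise, the positive constants $c,C$ depend only on the group and its action (hence on $d$), and on the order of the derivative or moment involved. Our definitions apply to any compact group acting orthogonally on a Euclidean space. A superscript $H$ indicates that they refer to the action of $H$.

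\section{Likelihood geometry of the model}\label{sec:geometry}

Let $\PP_\theta$ be the law of one observation. Its density, and the empirical and population log-likelihoods, are
\[
L(y,\theta)=(2\pi)^{-d/2}\int_Ge^{-\|y-g\theta\|^2/2}\diff g,\qquad
\hat\Psi_n(\theta)=\frac1n\sum_{i=1}^n\log L(Y_i,\theta),\qquad
\Psi(\theta)=\E_{\theta^*}[\hat\Psi_n(\theta)].
\]
Write $K(\theta,\theta')=\mathrm{KL}(\PP_\theta\|\PP_{\theta'})$, so that $K(\theta^*,\theta)=\Psi(\theta^*)-\Psi(\theta)$. The Fisher information is $I(\theta^*)=-\diff^2\Psi(\theta^*)$.

The invariant polynomials of $G$ separate the orbits and form a finitely generated algebra \cite{Weyl,DK}. Let $\bsep$ be the least $k$ such that those of degree at most $k$ separate the orbits, and let $\beta$ be the least $k$ such that they generate the algebra. Put
\[
M_j(x)=\int_G(gx)^{\otimes j}\diff g,\qquad \Delta_k(x,y)=\max_{1\le j\le k}\|M_j(x)-M_j(y)\|.
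\]
The entries of $M_j$ span the homogeneous invariant polynomials of degree $j$. Since $x$ and the fixed vector $M_1(x)$ have the same linear invariants, $\bsep\ge2$ unless $G$ is trivial. Consider the modulus
\[
\omega(t)=\max\{\rho(x,y):\ \|x\|,\|y\|\le1,\ \Delta_\beta(x,y)\le t\}.
\]
It is nondecreasing, it is at least $ct$ on $(0,1]$, and by compactness it tends to $0$ with $t$. It is semialgebraic, because $\rho(x,y)=\min\{\|z-y\|:\Delta_\beta(z,x)=0\}$. A semialgebraic function has a Puiseux expansion to the right of $0$ \cite{BCR}. Hence there is a unique rational number $\kappa\ge1$ such that
\begin{equation}\label{eq:kappa}
\omega(t)\asymp t^{1/\kappa},\qquad 0<t\le1 .
\end{equation}
This is a \L ojasiewicz exponent. Such exponents appear for separating invariants in \cite{Sha}, for example. Finally, for $k\ge1$ let $[f]_k=\max_{1\le j\le k}\sup_z\|\diff^jf(z)\|$, and define
\[
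D_k(x,y)=\sup\{|f(x)-f(y)|:\ f\text{ smooth and $G$-invariant},\ [f]_k\le1\},\qquad D=D_\beta .
\]

\begin{theorem}\label{thm:geometry}
Let $G$ be a compact subgroup of $\mathcal O(d)$.
\begin{enumerate}
\item For all $\theta,\theta'\in\R^d$, $K(\theta,\theta')\asymp D(\theta,\theta')^2$.
\item For pairs in the unit ball, $D\asymp\Delta_\beta$. For all pairs in $\R^d$, $c\min(\rho,\rho^\kappa)\le D\le\rho$.
\item One has $\bsep\le\kappa\le\beta$. If $G$ is abelian, then $\kappa=\bsep$.
\end{enumerate}
\end{theorem}

The heart of the proof is the next lemma. It says that test functions with more than $\beta$ bounded derivatives distinguish orbits as well as those with $\beta$.

\begin{lemma}\label{lem:main}
For pairs in the unit ball, $D\asymp\Delta_\beta$. For all pairs in $\R^d$, $D\le CD_{\beta+1}$ and $\min(\rho,\rho^\kappa)\le CD$.
\end{lemma}

We need three more lemmas. The first gives bounds on the log-likelihood that do not depend on the size of the orbit.

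\begin{lemma}\label{lem:lik}
For all $y,\theta,\theta'\in\R^d$ and $j\ge1$,
\begin{enumerate}
\item $\|\partial_\theta^j\log L(y,\theta)\|\le C(1+\rho(y,\theta))^j$;
\item $\log L(y,\theta')-\log L(y,\theta)\le C(1+\rho(y,\theta)^2)-\rho(\theta,\theta')^2/16$.
\end{enumerate}
\end{lemma}

\begin{lemma}\label{lem:basic}
Let $G$ act orthogonally on a Euclidean space $V$, and let $k\ge1$.
\begin{enumerate}
\item $c\min(\rho,\rho^k)\le D_k\le D_1=\rho$.
\item If $f$ is smooth and invariant and $\rho(x,y)\le r$, then
\[
|f(x)-f(y)|\le C_r\,D_k(x,y)\max_{1\le j\le k}\ \sup_{\|z-x\|\le r+1}\|\diff^jf(z)\| .
\]
\item Let $V=V_0\oplus V_1$ be an orthogonal sum, with $V_0$ fixed pointwise by $G$. For $v,v'\in V_0$ and $w,w'\in V_1$, one has $D_k(v+w,v'+w')\asymp\|v-v'\|+D_k(w,w')$, where the last term is computed in $V_1$.
\item For $\lambda>0$, $\min(\lambda,\lambda^k)D_k(x,y)\le D_k(\lambda x,\lambda y)\le\max(\lambda,\lambda^k)D_k(x,y)$. The same holds for $\Delta_k$.
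\end{enumerate}
\end{lemma}

\begin{lemma}\label{lem:abelian}
If $G$ is abelian and $k=\bsep$, then $\rho^k\le C\Delta_k$ for pairs in the unit ball.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:geometry}]
Part (ii) follows from Lemmas~\ref{lem:main} and~\ref{lem:basic}(i). The same lemmas give $\rho^\beta\le C\Delta_\beta$ on the unit ball, so $\kappa\le\beta$. Next, choose $x,y$ in the unit ball, in distinct orbits, with $M_j(x)=M_j(y)$ for all $j<\bsep$. For $0<t\le1$,
\begin{equation}\label{eq:pair}
\rho(tx,ty)=t\rho(x,y),\qquad \Delta_\beta(tx,ty)\le2t^{\bsep}.
\end{equation}
Hence $\kappa\ge\bsep$, and Lemma~\ref{lem:abelian} completes (iii). It remains to prove (i). We write $K,D,\rho$ for the values at $(\theta,\theta')$.

\emph{Upper bound.} If $\rho\ge1$, then $K\le\rho^2/2$ by the joint convexity of the divergence, and $\rho\le CD$ by (ii). Suppose $\rho\le1$. The function $\log L(y,\cdot)$ is invariant, so Lemmas~\ref{lem:lik}(i) and~\ref{lem:basic}(ii) give
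\[
|\log L(y,\theta)-\log L(y,\theta')|\le C(1+\rho(y,\theta))^\beta D .
\]
Let $p=L(\cdot,\theta)$ and $q=L(\cdot,\theta')$. Since $|p-q|\le\max(p,q)|\log(p/q)|$,
\[
K\le\int(p-q)\log\frac pq\le\int(p+q)\log^2\frac pq\le CD^2 .
\]
In the last step we used that $\rho(Y_1,\theta)\le1+\|\eps_1\|$ under both laws.

\emph{Lower bound.} Fix a radial Schwartz function $\eta$ with integral $1$ and compactly supported Fourier transform. Put $\eta_s=s^{-d}\eta(\cdot/s)$. Dividing Fourier transforms shows that $\eta_s=k_s*\phi$, where $\phi$ is the standard Gaussian density and $k_s$ is a radial Schwartz function. Let $\Lambda_s=\int|k_s|$.

Take an invariant $f$ with $[f]_{\beta+1}\le1$. The function $f_s=f*\eta_s$ is invariant and satisfies $[f-f_s]_\beta\le Cs$. The function $h=f*k_s$ is invariant and $\Lambda_s$-Lipschitz. By invariance, $h(Y_1)$ under $\PP_x$ has the law of $h(x+\eps_1)$, whose mean is $f_s(x)$. Gaussian concentration therefore gives
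\[
\log\E_{\theta'}\,e^{t(h(Y_1)-f_s(\theta'))}\le t^2\Lambda_s^2/2,\qquad t\in\R .
\]
By the variational formula for the divergence, used as in \cite{BG}, $t(f_s(\theta)-f_s(\theta'))\le K+t^2\Lambda_s^2/2$ for every $t$. Thus $|f_s(\theta)-f_s(\theta')|\le\Lambda_s\sqrt{2K}$. Taking the supremum over $f$ and using Lemma~\ref{lem:main},
\[
cD\le D_{\beta+1}\le CsD+\Lambda_s\sqrt{2K}.
\]
The choice $s=c/(2C)$ concludes the proof.
\end{proof}

We now look near one signal. For $a\in V$, let $H$ be its stabilizer, $T$ the tangent space of its orbit at $a$, and $N=T^\perp$. The action of $H$ on $N$ is the \emph{slice} at $a$. If $x$ is a point of its own orbit closest to $a$, then $a$ is a point of its own orbit closest to $x$, so $x-a\in N$.

Say that an action has property $(P_k)$ if every invariant polynomial $q$ satisfies $|q(x)-q(y)|\le C_q\Delta_k(x,y)$ on the unit ball. By scaling, this then holds on every ball. Every action has property $(P_\beta)$, for its own $\beta$.

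\begin{lemma}\label{lem:slice}
For each $a\in V$ there is $r=r(a)\in(0,1]$ such that the following holds for $k\ge1$ and $u,u'\in N$ of norm at most $r$. The constants may depend on $a$ and $k$.
\begin{enumerate}
\item $D_k(\lambda(a+u),\lambda(a+u'))\asymp D_k^H(\lambda u,\lambda u')$, uniformly in $\lambda\ge1$.
\item If the action of $G$ has property $(P_k)$, so does the slice, and $\Delta_k(a+u,a+u')\asymp\Delta_k^H(u,u')$.
\end{enumerate}
\end{lemma}

From now on, in the main text, $H,T,N,r$ refer to $a=\theta^*$. Write $N=F\oplus W$, where $F$ consists of the vectors of $N$ fixed by $H$ and $W$ is its orthogonal complement in $N$. Let $\beta^*$ and $\kappa^*$ be the numbers $\beta$ and $\kappa$ of the slice, and let $\Delta^H=\Delta^H_{\beta^*}$. If $G$ is finite, then $T=\{0\}$, and $F$ and $W$ are the range and the null space of $\bar H$. The next corollary thus contains \cite[Theorem~1 and Corollary~2]{Bru}.

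\begin{corollary}\label{cor:local}
Let $u=v+w$ and $u'=v'+w'$ in $F\oplus W$ have norm at most $r$. With constants depending on $\theta^*$, one has $\rho(\theta^*+u,\theta^*+u')\asymp\rho^H(u,u')$ and
\[
K(\theta^*+u,\theta^*+u')\asymp\Delta^H(u,u')^2\asymp\|v-v'\|^2+\Delta^H(w,w')^2 .
\]
In particular $K(\theta^*,\theta^*+u)\asymp\|v\|^2+\|w\|^4$, and the null space of $I(\theta^*)$ is $T\oplus W$.
\end{corollary}

\begin{proof}
The claim about $\rho$ is Lemma~\ref{lem:slice}(i) with $k=\lambda=1$. By Theorem~\ref{thm:geometry} and scaling, $\sqrt K\asymp\Delta_\beta$ on bounded sets. Lemma~\ref{lem:slice}(ii) turns this into $\Delta_\beta^H(u,u')$. That quantity is equivalent to $\Delta^H(u,u')$, since the slice has both $(P_\beta)$ and $(P_{\beta^*})$. The second equivalence follows from Lemmas~\ref{lem:main} and~\ref{lem:basic}(iii), applied to the slice.

If $W\ne\{0\}$, then $\beta^*\ge2$. For $w\in W$ we have $M_1^H(w)=0$, $\operatorname{Tr}M_2^H(w)=\|w\|^2$ and $\|M^H_j(w)\|\le\|w\|^j$. Hence $\Delta^H(w,0)\asymp\|w\|^2$. Finally, $\Psi$ is maximal along the orbit of $\theta^*$, so $I(\theta^*)$ is positive semidefinite and vanishes on $T$. On $N$, $u^\top I(\theta^*)u=\lim_{t\to0}2K(\theta^*,\theta^*+tu)/t^2\asymp\|v\|^2$.
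\end{proof}

For finite groups, the dependence on $\theta^*$ can be expressed through the separation of the centers. Let $\tau=\min(1,\min_{g\notin H}\|g\theta^*-\theta^*\|)$, with $\tau=1$ if $H=G$.

\begin{corollary}\label{cor:finite}
Let $G$ be finite, and let $\theta=\theta^*+v+w$ with $v\in F$, $w\in W$ and $\|v+w\|=\rho(\theta,\theta^*)$. With $D=D(\theta,\theta^*)$ and $C$ depending only on $G$,
\[
\|v\|\le C\tau^{1-\beta}D,\qquad \|w\|\le C\tau^{1-\beta/2}(D^{1/2}+D).
\]
\end{corollary}

\begin{proof}
The trivial group is immediate, so let $\beta\ge2$, and put $\rho=\|v+w\|$. By Lemma~\ref{lem:basic}(i), $\rho\le CD$ if $\rho\ge1$, and $\tau^{\beta-j}\rho^j\le CD$ for $j=1,2$ if $\tau/4\le\rho\le1$. Both cases give the result.

Suppose $\rho<\tau/4$. Let $\chi$ be smooth and radial, equal to $1$ on the ball of radius $1/4$ and to $0$ outside the ball of radius $1/3$. Let $q$ be either $z\mapsto e^\top z$, with $e\in F$ of norm at most $1$, or $z\mapsto\|z-\bar Hz\|^2$. It is $H$-invariant and homogeneous, of degree $j=1$ or $j=2$. The invariant function
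\[
f(z)=\frac1{|H|}\sum_{g\in G}\chi\Big(\frac{gz-\theta^*}\tau\Big)\,q(gz-\theta^*)
\]
satisfies $[f]_\beta\le C\tau^{j-\beta}$. At $\theta$ and at $\theta^*$, the terms with $g\notin H$ vanish, so $f(\theta)-f(\theta^*)=q(v+w)$. Hence $|q(v+w)|\le C\tau^{j-\beta}D$, which gives both bounds.
\end{proof}

\section{Statistical rates}\label{sec:rates}

By Lemma~\ref{lem:lik}(ii), $\hat\Psi_n$ attains its maximum on every nonempty closed subset of $\R^d$. All maximizers and minimizers below are chosen measurably. The first result applies to the MLE over any closed set that contains $\theta^*$, including $\R^d$.

\begin{theorem}\label{thm:mle}
Let $\theta^*\in\R^d$, $n\ge1$ and $p\ge1$. If $\hat\Psi_n(\hat\theta_n)\ge\hat\Psi_n(\theta^*)$ almost surely, then
\[
\|D(\hat\theta_n,\theta^*)\|_{L^p}\le Cn^{-1/2}\qquad\text{and}\qquad\|K(\theta^*,\hat\theta_n)\|_{L^p}\le Cn^{-1},
\]
where $C$ depends only on $G$ and $p$.
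\end{theorem}

\begin{proof}
By Theorem~\ref{thm:geometry}(i) and Jensen's inequality, it suffices to prove the first bound for $p>\max(d,2)$. Write $D=D(\hat\theta_n,\theta^*)$ and $S=\frac1n\sum_i\|\eps_i\|^2$. Since $\rho(Y_i,\theta^*)\le\|\eps_i\|$, Lemma~\ref{lem:lik}(ii) yields
\[
\rho(\hat\theta_n,\theta^*)^2\le C_0(1+S).
\]
If $S>2d$, this gives $D\le\rho(\hat\theta_n,\theta^*)\le C(S-d)$.

If $S\le2d$, then $\rho(\hat\theta_n,\theta^*)\le r_1:=(C_0(1+2d))^{1/2}$. The random function $Z=\hat\Psi_n-\Psi$ is invariant, and it is smooth by Lemma~\ref{lem:lik}(i). Let $B$ be the ball with center $\theta^*$ and radius $r_1+1$, and put $\Xi=\max_{1\le j\le\beta}\sup_B\|\diff^jZ\|$. Theorem~\ref{thm:geometry}(i), the hypothesis on $\hat\theta_n$ and Lemma~\ref{lem:basic}(ii) give, in this order,
\[
cD^2\le\Psi(\theta^*)-\Psi(\hat\theta_n)\le Z(\hat\theta_n)-Z(\theta^*)\le C\,\Xi\,D .
\]
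In both cases, therefore, $D\le C(\Xi+|S-d|)$.

For $z\in B$ and $1\le j\le\beta+1$, each entry of $\diff^jZ(z)$ is an average of $n$ independent centered variables. By Lemma~\ref{lem:lik}(i), their $p$-th moments are at most $C$. The Marcinkiewicz--Zygmund inequality gives $\E\|\diff^jZ(z)\|^p\le Cn^{-p/2}$, and likewise $\E|S-d|^p\le Cn^{-p/2}$. Since $p>d$, the Sobolev embedding on $B$ gives
\[
\E\,\Xi^p\le C\sum_{j=1}^{\beta+1}\int_B\E\|\diff^jZ(z)\|^p\diff z\le Cn^{-p/2}.\qedhere
\]
\end{proof}

All our lower bounds use Le Cam's two-point method. If $nK(\theta,\theta')\le1/2$, the laws of the two samples are within $1/2$ in total variation. Every estimator $\tilde\theta$ then satisfies
\begin{equation}\label{eq:lecam}
\max\{\E_\theta\,\rho(\tilde\theta,\theta),\ \E_{\theta'}\,\rho(\tilde\theta,\theta')\}\ge\rho(\theta,\theta')/8 .
\end{equation}

\begin{remark}
Theorem~\ref{thm:mle} is optimal at each signal in the following sense. Let $K_\delta=\inf\{K(\theta^*,\theta):\rho(\theta,\theta^*)\ge\delta\}$. The MLE misses $\theta^*$ by $\delta$ or more with probability at most $C/(nK_\delta)$. On the other hand, if $nK_\delta<1/2$, some alternative at distance at least $\delta$ cannot be reliably tested against $\theta^*$.

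Also, if the divergence at noise level $\sigma$ is at least $c\sigma^{-2k}\rho^2$ on the parameter set, as assumed in \cite{BNR}, then the constrained MLE has risk at most $C\sigma^k/\sqrt n$, with no remainder.
\end{remark}

For $\Theta\subseteq\R^d$, let $\mathcal R_{n,\sigma}(\Theta)=\inf_{\tilde\theta}\sup_{\theta\in\Theta}\E_\theta\,\rho(\tilde\theta,\theta)$ be the minimax risk at noise level $\sigma$.

\begin{theorem}\label{thm:minimax}
For every compact group $G\subseteq\mathcal O(d)$, all $n\ge1$ and all $\sigma>0$,
\[
\mathcal R_{n,\sigma}(\R^d)\asymp\sigma\,n^{-1/(2\kappa)},
\]
and the unconstrained MLE attains this rate. If $\kappa=\bsep$, then for all $R>0$,
\[
\mathcal R_{n,\sigma}(\{\|\theta\|\le R\})\asymp\min(R,\ \sigma\,n^{-1/(2\kappa)}),
\]
and the MLE over the ball attains this rate. The constants depend only on $G$.
\end{theorem}

\begin{proof}
Rescale to $\sigma=1$. Theorem~\ref{thm:geometry}(ii) gives $\rho\le C(D+D^{1/\kappa})$, so Theorem~\ref{thm:mle} bounds the risk of either MLE by $Cn^{-1/(2\kappa)}$. The error of the constrained MLE is also at most $2R$.

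For the first lower bound, take a pair that attains $\omega(t)$ with $t=c_1n^{-1/2}$. By Theorem~\ref{thm:geometry}, its divergence is at most $Ct^2\le1/(2n)$ if $c_1$ is small. Now apply \eqref{eq:kappa} and \eqref{eq:lecam}. For the second, use in the same way the pair \eqref{eq:pair} with $t=c_1\min(R,n^{-1/(2\kappa)})$.
\end{proof}

We return to $\sigma=1$ and to the two components of the error. Let $\hat\theta_n$ be the unconstrained MLE, let $\hat g$ minimize $\|g\hat\theta_n-\theta^*\|$, and write $\hat g\hat\theta_n-\theta^*=\hat v+\hat w\in F\oplus W$.

\begin{theorem}\label{thm:local}
Let $G$ be compact, $\theta^*\in\R^d$ and $p\ge1$. Suppose that the data follow $\PP_\theta$, where $\theta=\theta^*+v+w$ with $v\in F$, $w\in W$ and $\|v+w\|\le r/2$. The following bounds hold for all $n\ge1$. In (i) and (ii), $C$ depends only on $G,\theta^*,p$.
\begin{enumerate}
\item $\|\hat v-v\|_{L^p}\le Cn^{-1/2}$ and $\|\rho^H(\hat w,w)\|_{L^p}\le Cn^{-1/(2\kappa^*)}$.
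\item If $w=0$, then $\|\hat w\|_{L^p}\le Cn^{-1/4}$.
\item For $0<s\le r/2$, $\mathcal R_{n,1}(\{\|\theta-\theta^*\|\le s\})\asymp n^{-1/(2\kappa^*)}$, with constants depending on $G,\theta^*,s$. The MLE attains this rate.
\item If $G$ is finite and $\theta=\theta^*$, then, with $C$ depending only on $G$ and $p$,
\[
\|\hat v\|_{L^p}\le C\tau^{1-\beta}n^{-1/2},\qquad\|\hat w\|_{L^p}\le C\tau^{1-\beta/2}n^{-1/4}.
\]
\end{enumerate}
\end{theorem}

\begin{proof}
Put $u=v+w$, $\hat u=\hat v+\hat w$ and $D=D(\hat\theta_n,\theta)$. If $\|\hat u\|\le r$, Corollary~\ref{cor:local} gives $\|\hat v-v\|+\Delta^H(\hat w,w)\le CD$. By \eqref{eq:kappa} for the slice, $\rho^H(\hat w,w)\le CD^{1/\kappa^*}$. If moreover $w=0$, then $\|\hat w\|^2\le CD$.

If $\|\hat u\|>r$, then $\rho(\hat\theta_n,\theta)\ge\|\hat u\|/2\ge r/2$. By Theorem~\ref{thm:geometry}(ii), $\|\hat u-u\|\le4\rho(\hat\theta_n,\theta)\le CD$. Parts (i) and (ii) now follow from Theorem~\ref{thm:mle}.

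Every point of the ball in (iii) has an orbit that contains some $\theta^*+u$ with $u\in N$ and $\|u\|\le s$. Since $\rho(\hat\theta_n,\theta)\le\|\hat v-v\|+\rho^H(\hat w,w)$, part (i) gives the upper bound. For the lower bound, let $u,u'\in N$ attain the modulus $\omega^H(c_1n^{-1/2})$ of the slice, with $c_1$ small. Apply Corollary~\ref{cor:local} and \eqref{eq:lecam} to $\theta^*+su$ and $\theta^*+su'$.

Part (iv) follows from Corollary~\ref{cor:finite} and Theorem~\ref{thm:mle}.
\end{proof}

The fast component thus keeps its rate on a whole neighborhood of $\theta^*$. The rate $n^{-1/4}$ of the slow component extends to a neighborhood only when $\kappa^*\le2$. Unlike the pointwise rates, the local minimax rate depends on the structure of the stabilizer.

\section{Examples}\label{sec:examples}

The facts from invariant theory used here can be found in \cite{DK,Hum,Weyl}. By Noether's bound, $\kappa\le|G|$ for every finite group, and $\kappa^*\le|H|$ whenever the stabilizer is finite.

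\subsection{If $G$ is a nontrivial group of the form $\{\pm I\}$ or $\{\pm1\}^d$}
The invariants are generated in degree $2$, so $\kappa=2$. The rate $\sigma n^{-1/4}$ holds uniformly over $\R^d$.

\subsection{If $G$ is a finite reflection group}
The algebra of invariants has $d$ homogeneous generators. Fewer than $d$ of them have degree below $\beta$. By invariance of domain, these cannot be injective near a point $a$ with trivial stabilizer. Hence $\kappa=\bsep=\beta$, which is the Coxeter number if $G$ is irreducible. Stabilizers are again reflection groups, so $\kappa^*$ is the largest degree of $H$. For permutations of the coordinates, $\kappa=d$, and $\kappa^*$ is the largest multiplicity among the entries of $\theta^*$.

These groups show that the factor $\tau^{1-\beta}$ in Corollary~\ref{cor:finite} is sharp. Take $\|a\|=1$ and a unit vector $e$ annihilated by the differentials at $a$ of the generators of degree below $\beta$. For $0<t<1$, the derivative of $M_j$ at $ta$ along $e$ vanishes if $j<\beta$ and is $O(t^{\beta-1})$ if $j=\beta$. Theorem~\ref{thm:geometry} gives $e^\top I(ta)e\le Ct^{2\beta-2}$, while $\tau\asymp t$ at $ta$.

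\subsection{If $G$ shifts the coordinates cyclically}
Let $d\ge3$ and $q=|H|$. A generator of $H$ rotates the plane of the first Fourier mode by $2\pi/q$. If $q\ge2$, the invariants of degree below $q$ restrict on this plane to functions of the norm, so they do not separate the orbits. With Noether's bound, this gives $\kappa^*=|H|$, and taking $\theta^*=0$ gives $\kappa=d$. The minimax rate is $\sigma n^{-1/(2d)}$ globally, and the exponent near $\theta^*$ is $1/(2|H|)$.

\subsection{If $G$ is the circle acting on band-limited signals}
Let $s\ge2$, and let $t\in\R/2\pi\mathbb Z$ act on $(z_0,\dots,z_s)\in\R\times\mathbb C^s$ by $z_j\mapsto e^{\mathrm ijt}z_j$. An invariant monomial in the $z_j,\bar z_j$ with $j\ge1$ corresponds to a list of nonzero integers in $[-s,s]$ with sum zero. A list with no proper zero-sum sublist has at most $2s-1$ terms \cite{Lam}, so $\beta\le2s-1$.

Now suppose that only $z_{s-1}$ and $z_s$ are nonzero. Since $s-1$ and $s$ are coprime, the invariants of degree below $2s-1$ depend only on $|z_{s-1}|$ and $|z_s|$, and they do not separate the orbits. Hence $\kappa=\bsep=2s-1$, and
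\[
\mathcal R_{n,\sigma}(\{\|\theta\|\le1\})\asymp\min(1,\ \sigma n^{-1/(4s-2)}).
\]
Adding the same constant to $z_0$ in two signals changes neither $K$ nor $\rho$. The rate is therefore the same under the normalization $b^{-1}\le\|\theta\|\le b$ of \cite{BNR}, for fixed $b>1$. This answers their question. With nonzero Fourier coefficients bounded below, their rate is $\sigma^{2s-1}/\sqrt n$.

\subsection{If $G$ rotates a configuration of points}
Let $G$ act on $m$ points of $\R^\ell$, with $m\ge\ell\ge2$. For $\mathcal O(\ell)$, the inner products generate the invariants, so $\kappa=2$. For $\mathcal{SO}(\ell)$, one must add the $\ell\times\ell$ determinants. The invariants of degree below $\ell$ do not distinguish a configuration of full rank from its mirror image, so $\kappa=\ell$.

\section{Conclusion}

For every compact group of isometries, maximum likelihood attains the global minimax rate at all noise levels, and the local minimax rate near every signal. Both rates are determined by invariant polynomials: those of the group in the first case, and those of the slice in the second. The pointwise rates $n^{-1/2}$ and $n^{-1/4}$ come from the invariants of degrees one and two of the slice.

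Some questions remain open. We have $\kappa=\bsep$ for abelian groups and whenever $\bsep=\beta$, but we do not know whether this equality always holds, or whether $\kappa$ is always an integer. Our constants come from compactness arguments, so their dependence on the group and the dimension is not explicit. We have also not addressed the computation of the MLE.

\appendix

\section{Proof of the main lemmas}

\subsection{Proof of Lemma~\ref{lem:main}}

The proof uses only Lemmas~\ref{lem:basic} and~\ref{lem:slice}, which are proved independently in Appendix~\ref{app:B}. Steps 1 and 2 are inductions on $\dim V$, over all orthogonal actions of compact groups. The case $V=\{0\}$ is trivial. Both steps rely on the following two observations.

First, if $\|a\|=1$, then $a$ is normal to its orbit and fixed by its stabilizer $H$. The slice at $a$ therefore splits as $N=\R a\oplus N'$, where $N'$ is $H$-invariant and $\dim N'<\dim V$.

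Second, finitely many of the open sets $\{x:\rho(x,a)<r(a)/2\}$, with $\|a\|=1$, cover the unit sphere. Fix such a finite family, and let $r_0$ be the least of its radii $r(a)/2$. Moving points along their orbits to be closest to $a$ gives:
\begin{quote}
$(*)$ If $\|x\|=1$ and $\rho(x,y)\le r_0$, then for some $a$ in the family the orbits of $x$ and $y$ contain points $a+u$ and $a+u'$, with $u,u'\in N$ of norm at most $r(a)$.
\end{quote}

\paragraph{Step 1: Property $(P_k)$ implies $D_k\le C\Delta_k$ on the unit ball.}
Let $\|a\|=1$. By Lemma~\ref{lem:slice}(ii), the slice has property $(P_k)$. So does the action of $H$ on $N'$, since invariant polynomials on $N'$ extend to $N$ by orthogonal projection.

Write $u=v+w$ and $u'=v'+w'$ in $\R a\oplus N'$, both of norm at most $r(a)$. The vector $v$ is a projection of $M_1^H(u)$, and $M_j^H(w)$ is a projection of $M_j^H(u)$. Lemma~\ref{lem:basic}(iii) and the induction hypothesis give
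\[
D_k^H(u,u')\le C\big(\|v-v'\|+\Delta_k^H(w,w')\big)\le C\Delta_k^H(u,u').
\]
By both parts of Lemma~\ref{lem:slice}, $D_k(a+u,a+u')\le C\Delta_k(a+u,a+u')$.

In view of $(*)$, the claim holds when $\|x\|=1$ and $\rho(x,y)\le r_0$. On the compact set where $\|x\|=1$, $\|y\|\le1$ and $\rho(x,y)\ge r_0$, we have $D_k\le2$. There $\Delta_k$ is bounded below, because $(P_k)$ implies that it vanishes only on pairs in the same orbit. Hence
\begin{equation}\label{eq:sphere}
D_k(x,y)\le C\Delta_k(x,y)\qquad\text{whenever }\max(\|x\|,\|y\|)=1 .
\end{equation}

Now let $t=\max(\|x\|,\|y\|)\in(0,1]$, and let $f$ be invariant with $[f]_k\le1$. Write $f=f_0+f_1$, where $f_0$ is the Taylor polynomial of degree $k-1$ at the origin. Both parts are invariant. Averaging $f_0$ over $G$ shows that
\[
f_0(x)=f(0)+\sum_{j=1}^{k-1}\frac1{j!}\langle\diff^jf(0),M_j(x)\rangle ,
\]
so $|f_0(x)-f_0(y)|\le C\Delta_k(x,y)$. The remainder satisfies $\|\diff^jf_1(z)\|\le C\|z\|^{k-j}$ for $1\le j\le k$. The derivatives of $z\mapsto t^{-k}f_1(tz)$ of these orders are therefore bounded on the ball of radius $4$, uniformly in $t$. By Lemma~\ref{lem:basic}(ii), \eqref{eq:sphere} and the homogeneity of the $M_j$,
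\[
|f_1(x)-f_1(y)|\le Ct^kD_k(x/t,y/t)\le Ct^k\Delta_k(x/t,y/t)\le C\Delta_k(x,y).
\]
Taking the supremum over $f$ completes Step 1.

\paragraph{Step 2: From the unit ball to the whole space.}
Let $j,l\ge1$, $\gamma\ge1$ and $\psi(t)=\min(t,t^\gamma)$. We claim that if
\begin{equation}\label{eq:psi}
\psi(D_j)\le CD_l
\end{equation}
holds for pairs in the unit ball, then it holds for all pairs in $V$, with another constant.

The function $\psi$ is nondecreasing, $\psi(t)\le t$, and $\psi(\lambda t)\le\lambda^\gamma\psi(t)$ for $\lambda\ge1$. By Lemma~\ref{lem:basic}(iv), if \eqref{eq:psi} holds on one ball centered at the origin, it holds on each such ball.

Let $\|a\|=1$. By Lemma~\ref{lem:slice}(i) with $\lambda=1$, inequality \eqref{eq:psi} holds for $H$ on a ball of $N$, hence on the unit ball of $N'$. By induction it holds on all of $N'$. Since $\psi(s+t)\le2^\gamma(s+\psi(t))$, Lemma~\ref{lem:basic}(iii) extends it to all of $N$. Using Lemma~\ref{lem:slice}(i) again, we obtain \eqref{eq:psi} for all pairs $(\lambda(a+u),\lambda(a+u'))$ with $\lambda\ge1$ and $u,u'\in N$ of norm at most $r(a)$. The constant does not depend on $\lambda$.

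Now take $x,y\in V$ not both in the unit ball, say $\lambda=\|x\|\ge1$. If $\rho(x/\lambda,y/\lambda)\le r_0$, then $(*)$ reduces the pair to the case just treated. Otherwise $\rho(x,y)\ge r_0$, and Lemma~\ref{lem:basic}(i) gives $\psi(D_j)\le\rho\le CD_l$. This proves the claim.

\paragraph{Step 3: Conclusion.}
Property $(P_\beta)$ holds, so Step 1 gives $D\le C\Delta_\beta$ on the unit ball. Applying Lemma~\ref{lem:basic}(ii) to the entries of $M_1,\dots,M_\beta$ gives $\Delta_\beta\le CD_{\beta+1}\le CD$ there. By \eqref{eq:kappa}, we also have $\rho^\kappa\le C\Delta_\beta\le CD$ there. Recall that $D_1=\rho$, and apply Step 2 with $(j,l,\gamma)=(\beta,\beta+1,1)$ and with $(j,l,\gamma)=(1,\beta,\kappa)$.\qed

\subsection{Proof of Lemma~\ref{lem:lik}}

Let $\mu_\theta$ be the law of $g\theta$, and let $m(\theta)>0$ be the mass that it gives to the closed ball of radius $1$ around $\theta$. By invariance of the Haar measure, the unit balls around all points of the orbit have this mass, and $m$ is constant on orbits. Every set of diameter at most $1$ either misses the orbit or lies in such a ball, so it has mass at most $m(\theta)$.

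Put $J_b(y,\theta)=\int e^{-b\|y-g\theta\|^2}\diff g$. Tiling $\R^d$ by cubes of diameter $1$, we get
\begin{equation}\label{eq:tile}
J_{1/4}(y,\theta)\le Cm(\theta),\qquad \mu_\theta(\{z:\|z-\theta\|\le t\})\le C(1+t)^dm(\theta).
\end{equation}
Considering the unit ball around a point of the orbit closest to $y$ gives the first inequality in
\begin{equation}\label{eq:J}
m(\theta)\,e^{-(1+\rho(y,\theta))^2/2}\le J_{1/2}(y,\theta)\le e^{-\rho(y,\theta)^2/4}J_{1/4}(y,\theta)\le Cm(\theta)\,e^{-\rho(y,\theta)^2/4}.
\end{equation}

(i) Let $\xi=g^\top y-\theta$, where $g$ has the law $\pi$ with density proportional to $e^{-\|y-g\theta\|^2/2}$. For $h\in\R^d$,
\[
\log L(y,\theta+h)-\log L(y,\theta)=-\|h\|^2/2+\log\E_\pi e^{h^\top\xi}.
\]
So $\partial_\theta^j\log L$ is the $j$-th cumulant of $\xi$, minus the identity if $j=2$. Its norm is at most $C(1+\E_\pi\|\xi\|^j)$. By \eqref{eq:tile} and \eqref{eq:J},
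\[
\E_\pi e^{\|\xi\|^2/4}=J_{1/4}(y,\theta)/J_{1/2}(y,\theta)\le Ce^{(1+\rho(y,\theta))^2/2}.
\]
Hence $\pi(\|\xi\|>t)\le Ce^{-t^2/8}$ for $t\ge2(1+\rho(y,\theta))$. Integrating this tail proves (i).

(ii) We may assume that $\|\theta'-\theta\|=\rho:=\rho(\theta,\theta')$. If $\|g\theta'-\theta'\|\le1$, then $\|g\theta-\theta\|\le1+2\rho$. By \eqref{eq:tile}, $m(\theta')\le C(1+\rho)^dm(\theta)$. Put $e=\rho(y,\theta)$. The triangle inequality gives $\rho(y,\theta')^2\ge\rho^2/2-e^2$. By \eqref{eq:J},
\[
\log\frac{L(y,\theta')}{L(y,\theta)}\le C+d\log(1+\rho)-\frac{\rho^2}8+\frac{e^2}4+\frac{(1+e)^2}2\le C(1+e^2)-\frac{\rho^2}{16}.
\]
This proves (ii).\qed

\section{Intermediate lemmas}\label{app:B}

\subsection{Proof of Lemma~\ref{lem:basic}}

Let $\zeta_s$ be the dilation by $s$ of a smooth radial probability density supported in the unit ball. Convolution with $\zeta_s$ preserves invariance.

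(i) Clearly $D_k\le D_1\le\rho$. The function $f=\rho(\cdot,x)*\zeta_s$ is within $s$ of $\rho(\cdot,x)$, and it satisfies $\|\diff f\|\le1$ and $\|\diff^jf\|\le Cs^{1-j}$. Letting $s\to0$ gives $D_1=\rho$. If $\rho=\rho(x,y)>0$, the choice $s=\rho/4$ gives $f(y)-f(x)\ge\rho/2$ and $[f]_k\le C\max(1,\rho^{1-k})$. This proves the lower bound.

(ii) Let $\chi$ be the convolution of the indicator of $\{\rho(\cdot,x)\le r+1/2\}$ with $\zeta_{1/2}$. It is invariant, it equals $1$ where $\rho(\cdot,x)\le r$, and it vanishes where $\rho(\cdot,x)\ge r+1$. Its derivatives are bounded independently of $x$.

Let $A$ be the maximum in the statement. The functions $f$ and $\|\diff^jf\|$ are invariant. On the support of $\chi$ we therefore have $\|\diff^jf\|\le A$ for $1\le j\le k$, and $|f-f(x)|\le(r+1)A$. Thus $[\chi\cdot(f-f(x))]_k\le C_rA$, and we use this function in the definition of $D_k$.

(iii) For the lower bound, use linear functions of $v$, and invariant functions of $w$ alone. For the upper bound, change first $v$ and then $w$, noting that $f(v'+\cdot)$ is invariant on $V_1$.

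(iv) Substituting $\lambda f(\cdot/\lambda)$ for $f$ gives
\begin{equation}\label{eq:dilate}
D_k(\lambda x,\lambda y)=\lambda\sup\{|f(x)-f(y)|:\ f\text{ smooth and invariant},\ \|\diff^jf\|\le\lambda^{j-1}\text{ for }1\le j\le k\},
\end{equation}
which implies the claim for $D_k$. For $\Delta_k$, use the homogeneity of $M_j$.\qed

\subsection{Proof of Lemma~\ref{lem:abelian}}

We use the following fact. If $\pi$ is a continuous homomorphism between compact matrix groups, then
\begin{equation}\label{eq:hom}
\operatorname{dist}(g,\ker\pi)\le C_\pi\|\pi(g)-I\| .
\end{equation}
Indeed, $\pi$ is a submersion onto its image, so it has a smooth local section that maps $I$ to $I$. This proves \eqref{eq:hom} when $\pi(g)$ is close to $I$, and boundedness gives the other case.

The trivial group is immediate, so let $k\ge2$. Decompose $\R^d$ into irreducible lines and planes. This gives coordinates $x_i$ in $\R$ or $\mathbb C$ such that $(gx)_i=\chi_i(g)x_i$. The character $\chi_i$ takes values in $U_i$, which is $\{\pm1\}$ for a line and the unit circle for a plane. The invariant monomials in the $x_i,\bar x_i$ span the complex-valued invariant polynomials.

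Let $x,y$ be in the unit ball, and put $t=\Delta_k(x,y)^{1/k}$. We must show that $\rho(x,y)\le Ct$, and we may assume that $0<t\le1$. Since $|x_i|^2$ is invariant, there is a constant $A\ge1$ such that $\big||x_i|-|y_i|\big|\le At$ for all $i$.

Order the coordinates so that $|x_1|\ge|x_2|\ge\cdots$. There are finitely many orders, so the constants below can be taken uniform. Let $l$ be the number of indices with $|x_i|>At$. For $i\le l$ we have $y_i\neq0$, and we define
\[
z_i=\frac{y_i/|y_i|}{x_i/|x_i|}\in U_i .
\]

Fix $j\le l$. Let $q$ be an invariant monomial of degree at most $k$ in the first $j$ coordinates and their conjugates. Then $|q(x)|\ge|x_j|^k$, and $q(z)$ is the ratio of the phases of $q(y)$ and $q(x)$. Therefore
\[
|q(z)-1|\le\frac{2|q(x)-q(y)|}{|q(x)|}\le C\Big(\frac t{|x_j|}\Big)^k\le\frac{Ct}{|x_j|}.
\]
These monomials are characters of $U_1\times\dots\times U_j$, and their common kernel is the image of $G$. To see this, take $z'$ in the kernel. The vectors $(z'_1,\dots,z'_j,0,\dots,0)$ and $(1,\dots,1,0,\dots,0)$ have the same invariants of degree at most $k=\bsep$, so they lie in one orbit. By \eqref{eq:hom}, there is $g_j\in G$ with
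\[
|\chi_i(g_j)-z_i|\le Ct/|x_j|\qquad\text{for all }i\le j .
\]

We now construct $h_j\in G$ with the sharper property that $|\chi_i(h_j)-z_i|\le Ct/|x_i|$ for all $i\le j$. Take $h_0=I$ and $h_1=g_1$. Given $h_{j-1}$, we have $|\chi_i(h_{j-1}^{-1}g_j)-1|\le Ct/|x_j|$ for $i<j$. By \eqref{eq:hom}, the kernel of $(\chi_1,\dots,\chi_{j-1})$ contains an element $e$ within $Ct/|x_j|$ of $h_{j-1}^{-1}g_j$. Put $h_j=h_{j-1}e$. This leaves the first $j-1$ characters unchanged, and $|\chi_j(h_j)-\chi_j(g_j)|\le Ct/|x_j|$, as required. There are at most $d$ steps, so the constants stay bounded.

For $i\le l$,
\[
|\chi_i(h_l)x_i-y_i|\le|x_i|\,|\chi_i(h_l)-z_i|+\big||x_i|-|y_i|\big|\le Ct .
\]
For $i>l$, the left side is at most $|x_i|+|y_i|\le3At$. Hence $\|h_lx-y\|\le Ct$.\qed

\subsection{Proof of Lemma~\ref{lem:slice}}

We use the invariant tubular neighborhood theorem \cite[Chapter~VI]{Bre}. For some $r\in(0,1]$, the map $[g,u]\mapsto g(a+u)$ is a diffeomorphism from $G\times_H\{u\in N:\|u\|<3r\}$ onto an open subset of $V$.

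Fix a smooth radial function $\chi$ on $N$, equal to $1$ for $\|u\|\le r$ and to $0$ for $\|u\|\ge2r$. For a smooth $H$-invariant function $f$ on $N$, define
\[
\mathcal Ef(g(a+u))=\chi(u)\,(f(u)-f(0))
\]
on this open set, and $\mathcal Ef=0$ elsewhere. The function $\mathcal Ef$ is smooth and $G$-invariant.

A local section of $G\to G/H$ provides a smooth map $\pi$ into $N$, independent of $f$, such that $\mathcal Ef=(\chi\cdot(f-f(0)))\circ\pi$ near the compact set $\{a+u:u\in N,\ \|u\|\le2r\}$. By invariance, it suffices to bound $\|\diff^j\mathcal Ef\|$ on that set. The product and chain rules, together with $|f(u)-f(0)|\le\|u\|\sup\|\diff f\|$, give
\begin{equation}\label{eq:ext}
[\mathcal Ef]_j\le C\,[f]_j,\qquad j\ge1 .
\end{equation}

(i) We use the formula \eqref{eq:dilate}. If $f$ is admissible there for $G$, then $f(a+\cdot)$ is admissible for the action of $H$ on $N$. This gives the upper bound on $D_k$. Conversely, let $f$ be admissible for $H$. Since $\lambda\ge1$, we have $[f]_j\le\lambda^{j-1}$ for $j\le k$. By \eqref{eq:ext}, $\mathcal Ef/C$ is admissible for $G$, with $C$ independent of $\lambda$. Finally, $\mathcal Ef(a+u)-\mathcal Ef(a+u')=f(u)-f(u')$, which gives the lower bound.

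(ii) Let $p_1,\dots,p_m$ generate the $G$-invariant polynomials. Schwarz's theorem \cite{Sch} states that every smooth $G$-invariant function on $V$ equals $\Phi(p_1,\dots,p_m)$ for some smooth function $\Phi$ on $\R^m$. Apply it to $\mathcal Eq$, where $q$ is an $H$-invariant polynomial on $N$. Since $\Phi$ is Lipschitz on bounded sets, property $(P_k)$ gives
\[
|q(u)-q(u')|\le C_q\,\Delta_k(a+u,a+u').
\]

In the other direction, each entry of $M_j(a+u)$ is an $H$-invariant polynomial in $u\in N$ of degree at most $j$. It is thus an affine combination of the entries of $M_1^H(u),\dots,M_j^H(u)$, and so
\[
\Delta_k(a+u,a+u')\le C\Delta_k^H(u,u').
\]
Together, the last two displays give $(P_k)$ for the slice on the ball of radius $r$, hence on the unit ball by scaling. Taking for $q$ the entries of $M_1^H,\dots,M_k^H$ gives the equivalence.\qed

\end{document}
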